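\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\pr}{\par\vspace{2mm}\noindent{\bf [Proof]}\quad}
\newcommand{\prend}{\hfill$\square$\par\vspace{4mm}}
\newcommand{\1}{{\bf 1}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CS}{{\cal S}}
\newcommand{\CH}{{\cal H}}
\newcommand{\CD}{{\cal D}}
\newcommand{\CY}{{\cal Y}}
\newcommand{\fp}{\mathfrak p}
\newcommand{\wt}{{\rm wt}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Span}{{\rm Span}_{\C}}

\newtheorem{thm}{Theorem}
\newtheorem{prn}[thm]{Proposition}
\newtheorem{cry}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{rmk}{Remark}

\begin{document}
\title{Fusion categories and $C_2$-cofiniteness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Zhu's finiteness condition is forced by the structure of a rational
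conformal field theory in genus zero and one. Namely, if a self-dual vertex operator
algebra $V$ of CFT-type has a fusion category of $C_1$-cofinite modules whose trace
functions span a representation of $SL_2(\Z)$, then $V$ is $C_2$-cofinite.
The main step is a truncation theorem for the intertwining operators of an arbitrary
fusion category of $C_1$-cofinite modules. It also proves the conjecture of Arakawa,
van Ekeren and Moreau on associated varieties for all finite extensions inside such
a category.
\end{abstract}

\section{Introduction}
In a rational conformal field theory, finitely many sectors close under fusion and
their torus amplitudes close under the modular group \cite{MS}. For vertex operator
algebras (VOAs), these two properties have been established under two different
finiteness conditions. To describe them, let $(V,Y,\1,\omega)$ be a VOA of central
charge $c$, with $Y(v,z)=\sum v_mz^{-m-1}$ and $Y(\omega,z)=\sum L(m)z^{-m-2}$.
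All our VOAs are of CFT-type, that is, $V=\C\1\oplus V_+$ with
$V_+=\oplus_{n>0}V_n$. A module means a grading-restricted generalized module, and
$M'$ is the contragredient of $M$. We write a simple module as
$M=\oplus_{l\geq0}M_{(l)}$, where $L(0)=h_M+l$ on $M_{(l)}$, and call $l$ the level.

The condition used in genus zero concerns modules. A module $M$ is $C_1$-cofinite
if $C_1(M)=\Span\{a_{-1}w\mid a\in V_+,w\in M\}$ has finite codimension. Such modules
form a braided monoidal category under the fusion product $\boxtimes$, see
\cite{H1}, \cite{H3}. This requires nothing of $V$, which is always $C_1$-cofinite
as a module. The condition used in genus one concerns $V$ itself. Set
$C_2(V)=\Span\{a_{-2}b\mid a,b\in V\}$. Then $R_V=V/C_2(V)$ is a graded Poisson
algebra with product $a_{-1}b$, and $V$ is $C_2$-cofinite if $\dim R_V<\infty$.
Zhu \cite{Z} imposed this condition in order to prove modular invariance. It does not
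appear among the axioms of a rational conformal field theory, and so it is a basic
question whether it excludes any such theory.

There are several results in this direction. Gaberdiel and Keller \cite{GK} studied
when a modular differential equation comes from a relation in $R_V$. Miyamoto
\cite{M2} deduced $C_2$-cofiniteness from the character for VOAs of moonshine type,
by means of the no-ghost theorem at $c=24$. Wang and Yang \cite{WY} proved that
modular invariance implies rationality, but they assume $C_2$-cofiniteness.
We will answer the question for an arbitrary fusion category of $C_1$-cofinite
sectors.

We call a finite set $\CS\ni V$ of inequivalent simple $C_1$-cofinite modules a
{\it fusion family} if the finite direct sums of its members are closed under
$\boxtimes$ and form a rigid category. When $V\cong V'$, rigidity is equivalent to
$\CS$ being closed under contragredients, by \cite{EP}. Let $V=\oplus_kV_{[k]}$ be
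Zhu's grading by $L[0]$ and let $o(v)$ be the weight-preserving operator of $v$. We
call $\CS$ {\it modular invariant} if the trace functions
$$Z_M(v,\tau)=\tr_M\,o(v)q^{L(0)-c/24}\qquad(M\in\CS,\ v\in V,\ q=e^{2\pi i\tau})$$
converge on the upper half plane and each $\gamma\in SL_2(\Z)$ has a matrix
$\rho(\gamma)$ such that
$Z_M(v,\cdot)|_k\gamma=\sum_{N\in\CS}\rho(\gamma)_{MN}Z_N(v,\cdot)$ for all $k$ and
$v\in V_{[k]}$. \\

\noindent
{\bf Main Theorem}\quad
{\it Let $V$ be a simple self-dual VOA of CFT-type. If $V$ has a modular invariant
fusion family, then $V$ is $C_2$-cofinite.} \\

We do not assume that $V$ is finitely generated, that its Zhu algebra is finite
dimensional, or that $\CS$ contains all simple modules. Together with \cite{WY},
Main Theorem gives:

\begin{cry}\label{CH}
A simple self-dual VOA of CFT-type is rational and $C_2$-cofinite if and only if it
has a modular invariant fusion family.
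\end{cry}

The difficulty is that $C_2(V)$ is defined by the action of $V$ on itself, whereas a
modular transformation mixes $V$ with the other sectors. We overcome it by a
truncation theorem for all sectors (Theorem \ref{TR}), which does not use modular
invariance and has a second application. Recall that $V$ is strongly finitely
generated if and only if $R_V$ is a finitely generated algebra. Then
$X_V={\rm Specm}\,R_V$ is the associated variety, and $V$ is quasi-lisse if $X_V$ has
finitely many symplectic leaves. Arakawa, van Ekeren and Moreau \cite{AEM}
conjectured that $X_W\to X_V$ is dominant for every finite extension $V\subseteq W$.
For finite group orbifolds this was proved by Riesen \cite{R}, after Miyamoto's
theorem \cite{M1} on solvable orbifolds of $C_2$-cofinite VOAs.

\begin{thm}\label{EX}
Let $V\subseteq W$ be VOAs of CFT-type with the same Virasoro element, and assume
that $W$ is a finite direct sum of members of a fusion family of $V$. Then $V$ is
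strongly finitely generated if and only if $W$ is, and in this case $X_W\to X_V$ is
finite and surjective. In particular, $V$ is $C_2$-cofinite (resp.\ quasi-lisse) if
and only if $W$ is.
\end{thm}

\begin{rmk}
The $C_1$-cofiniteness of the sectors is used throughout. Thus we do not prove Zhu's
conjecture that rationality alone implies $C_2$-cofiniteness, and we prove the
conjecture of \cite{AEM} only under the hypothesis of Theorem \ref{EX}. Modular
invariance cannot be omitted from Main Theorem: the simple ordinary modules of
$L_k(sl_2)$ at a non-integral admissible level form a fusion family \cite{CHY}, but
this VOA is not $C_2$-cofinite.
\end{rmk}

We end the introduction with the sources of the method. The main idea is that of
Miyamoto \cite{M1}. He regards the coefficients of $a_{-n}b$ modulo a $C_2$-subspace
as functions of $n$, transforms them by the skew-symmetry and the Borcherds identity,
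and uses the finite order of an automorphism to kill them. We do this for intertwining
operators. His two transformations become the exchange and the collision of two
points, and the finite order is replaced by the semisimplicity of the fusion ring.
To compare coefficient functions we use the $p$-curvature, following Katz \cite{K}.
Section 3 adapts the differential equations of \cite{H1} and the factorization of
conformal blocks \cite{NT}, and Section 5 uses the modular Wronskian \cite{Ma}.

\section{Truncated functionals}
Let $M_1,\dots,M_k$ be modules placed at distinct points $z_1,\dots,z_k$. For
$a\in V$ and a rational function $f(y)$ with poles only at the $z_i$ and $\infty$, we
define an operator on $M_1\otimes\cdots\otimes M_k$ by
$$a(f)=\sum_{i=1}^k{\rm Res}_u\,f(z_i+u)Y(a,u)^{(i)},$$
where $(i)$ indicates the action on the $i$-th factor. Then
$\omega(y)=\sum_i(L(0)+z_iL(-1))^{(i)}$ and $\1(f)=r(f)$, where $r(f)$ is the
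coefficient of $y^{-1}$ in the expansion of $f$ at $\infty$. The Borcherds identity
gives
$$[a(f),b(g)]=\sum_{m\geq0}\frac1{m!}(a_mb)(f^{(m)}g).\eqno{(2.1)}$$
If $k=2$ and $I(w_1\otimes w_2)=\CY(w_1,z_1-z_2)w_2$ for an intertwining operator
$\CY$, it also gives
$$I\circ a(f)=\sum_mf_ma_m\circ I,\quad\mbox{ where }
f=\sum_mf_m(y-z_2)^m\mbox{ at }\infty.\eqno{(2.2)}$$

In the rest of this section, $M$ and $N$ are $C_1$-cofinite modules placed at $1$ and
$0$. We call $\lambda\in(M\otimes N)^*$ {\it truncated} if, for each $a\in V$, we have
$\lambda\circ a(f)=0$ whenever $f$ vanishes at $\infty$ to a sufficiently high order.
This is the $P(1)$-compatibility condition, and we quote two facts from
\cite[Section 5.2]{HLZ}. The truncated functionals form a weak $V$-module $\CD$, whose
action is obtained from the operators $a(y^m)$ by the formula defining a
contragredient module. In particular, $L(0)\lambda=\lambda\circ\omega(y)$, and
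$\lambda\mapsto\lambda\circ a(y^{-j})$ lowers weights by $\wt(a)+j-1$. Furthermore, if
$E\subseteq\CD$ is a submodule which is grading-restricted, then there is an
intertwining operator $\CY_E$ of type $\binom{E'}{M\,N}$ with
$\lambda(w\otimes w')=\langle\lambda,\CY_E(w,1)w'\rangle$ for $\lambda\in E$.

For $K\geq1$, let $\CD_K\subseteq\CD$ be the space of $\lambda$ such that
$\lambda\circ a^1(f_1)\cdots a^e(f_e)=0$ whenever $a^i\in V_+$, $f_i=O(y^{-j_i})$ at
$\infty$, $j_i\geq1$ and $\sum j_i\geq K$.

\begin{lmm}\label{DK}
Let $\CY$ be the universal intertwining operator of $M\boxtimes N$. If
$\lambda\in\CD_K$ is a generalized $L(0)$-eigenvector, then
$\lambda(w\otimes w')=\langle\theta,\CY(w,1)w'\rangle$ for some
$\theta\in(M\boxtimes N)'$ of the same weight.
\end{lmm}

\pr
We first claim that $\CD_K\circ b(g)\subseteq\CD_{K+m+1}$ if $g=O(y^m)$ with $m\geq0$.
In a product $b(g)a^1(f_1)\cdots a^e(f_e)$, we move $b(g)$ to the right. By (2.1), a
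commutator with $a^i(f_i)$ is a sum of terms $b'(g')$ with $g'=O(y^{m-j_i})$. If
$m\geq j_i$, we continue with $b'(g')$. Otherwise $b'(g')$ is either a factor of order
at least $j_i-m$ with $b'\in V_+$, or a scalar which vanishes unless $j_i=m+1$. In
all cases the total order decreases by at most $m+1$, which proves the claim.

Hence the submodule $E$ generated by $\lambda$ lies in $\cup_K\CD_K$. It is spanned by
generalized eigenvectors whose weights lie in one coset of $\Z$. The space $\CD_1$ is
finite dimensional, since the relations for $f=y^{-1}$ and $f=(y-1)^{-1}$ determine its
elements, by induction on weight, from their values on the tensor product of
complements of $C_1(M)$ and $C_1(N)$. Every nonzero homogeneous element of $E$ is
sent to a nonzero element of $\CD_1$ by a product of operators $a(y^{-j})$ with
$a\in V_+$ and $j\geq1$. Therefore the weights of $E$ are bounded below. Modulo
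$\CD_1$, these operators embed each weight space of $E$ into a finite direct sum of
lower weight spaces, and so $E$ is grading-restricted. Since the graded dual of
$E'/C_1(E')$ is $E\cap\CD_1$, the module $E'$ is $C_1$-cofinite. Thus $\CY_E$ factors
through $\CY$.
\prend

\section{General setting}
We fix a fusion family $\CS$ and an algebra homomorphism $x:R_V\to\C$, which we also
regard as a functional on $V$. From now on $z_1,\dots,z_k,s$ are indeterminates. For
$M_1,\dots,M_k\in\CS$, let $\CH(M_1,\dots,M_k)$ be the quotient of
$\C(z_1,\dots,z_k,s)\otimes M_1\otimes\cdots\otimes M_k$ by the relations
$$a(f)w\equiv r(f)x(a)s^{\wt(a)}w,\eqno{(3.1)}$$
where $a\in V$ is homogeneous and $f$ vanishes at $\infty$. It is enough to take
$f=(y-z_i)^{-j}$ with $j\geq1$. The same definition applies to direct sums of members
of $\CS$, and it is additive.

Choose homogeneous bases of complements of the $C_1(M_i)$ and let $\{e_\alpha\}$ be the
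finite set of their tensor products. The level of a tensor is the sum of the levels of
its factors, and $l_\alpha$ denotes the level of $e_\alpha$. We set $\deg s=1$ and
$\deg z_i=-1$.

\begin{lmm}\label{RD}
A tensor $w$ of level $l$ satisfies $w\equiv\sum c_\alpha e_\alpha$, where
$c_\alpha$ is a homogeneous polynomial of degree $l-l_\alpha$ in $s$ and the
$(z_i-z_j)^{-1}$. Only the relations with $0<\wt(a)\leq l$ are needed for this.
\end{lmm}

\pr
For $f=(y-z_i)^{-1}$ and $a\in V_+$, the relation (3.1) reads
$$a_{-1}^{(i)}w\equiv x(a)s^{\wt(a)}w+\sum_{j\neq i}\sum_{m\geq0}
(z_i-z_j)^{-m-1}a_m^{(j)}w.$$
All tensors on the right have lower level than the one on the left, and the assertion
follows by induction.
\prend

\begin{lmm}\label{CN}
The operators $\nabla=s\partial_s+\omega(y)$ and
$\nabla_i=\partial_{z_i}+L(-1)^{(i)}$ act on the finite dimensional space
$\CH(M_1,\dots,M_k)$, and $[\nabla,\nabla_i]=0$.
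\end{lmm}

\pr
Let $f=(y-z_j)^{-m}$ with $m\geq1$. We have $[\nabla,a(f)]=a(g)$ with
$g=(\wt(a)-1)f-yf'$, and $r(g)=\wt(a)r(f)$. We also have
$[\nabla_i,a(f)]=a(\partial f/\partial z_i)$ and $r(\partial f/\partial z_i)=0$. Hence
the relations are preserved. The last assertion follows from $[L(0),L(-1)]=L(-1)$.
\prend

Clearly $(\CH,\nabla)$ is unchanged when two pairs $(M_i,z_i)$ and $(M_j,z_j)$ are
exchanged. We next let two points collide. Set $t=z_1-z_2$ and
$F=\C(z_2,\dots,z_k,s)$. Let $P=M_1\boxtimes M_2$ with universal intertwining operator
$\CY$, and set
$$\CH=\CH(M_1,\dots,M_k),\qquad\CH^\circ=\CH(P,M_3,\dots,M_k),$$
where $P$ is placed at $z_2$.

\begin{prn}\label{FA}
Let $\epsilon$ act on each simple summand $Q$ of $P$ as $h_Q-h_{M_1}-h_{M_2}$. Then
$$\sigma(w_1\otimes w_2\otimes w)=t^{-\epsilon}\CY(w_1,t)w_2\otimes w$$
defines an isomorphism $F((t))\otimes_{F(t)}\CH\to F((t))\otimes_F\CH^\circ$ which
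commutes with $\nabla$.
\end{prn}

\pr
The Borcherds identity for $\CY$ gives $\sigma\circ a(f)=a(\hat f)\circ\sigma$, where
$\hat f$ is the expansion of $f$ in powers of $t$. Since $r(\hat f)=r(f)$, the map
$\sigma$ is well-defined, and the case $a=\omega$, $f=y$ shows that it commutes with
$\nabla$. We also have $\sigma\nabla_1=(\partial_t+\epsilon/t)\sigma$.

By a solution we mean an $F(t)$-linear map $\phi$ from $\CH$ to
$\sum_{h\in\C}t^hF((t))[\log t]$ with $\phi\nabla_1=\partial_t\phi$. Let $\Lambda$ be
the $F[[t]]$-span of the vectors $t^{l_\alpha}e_\alpha$. By Lemma \ref{RD}, a vector
$t^lw$ with $w$ of level $l$ is a combination of them with coefficients in
$\C+tF[[t]]$. Hence $t\nabla_1$ preserves $\Lambda$ and its eigenvalues on
$\Lambda/t\Lambda$ lie in $\C$. So $t=0$ is a regular singular point, and the
solutions form an $F$-space of dimension $\dim\CH$.

Each $\phi^\circ\in{\rm Hom}_F(\CH^\circ,F)$ gives a solution
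$\phi^\circ t^\epsilon\sigma$. The map
$\phi^\circ\mapsto\phi^\circ t^\epsilon\sigma$ is injective because the coefficients of
$\CY$ span $P$. The $\phi^\circ t^\epsilon$ are all the solutions of the target of
$\sigma$. A nonzero cokernel of $\sigma$ would be regular singular with complex
exponents and would have a nonzero solution, and so $\sigma$ is surjective. To prove
that the dimensions agree, it remains to show that every solution $\phi$ arises from
some $\phi^\circ$.

For $w\in M_3\otimes\cdots\otimes M_k$ and homogeneous $w_1,w_2$, set
$$\lambda_w(w_1\otimes w_2)=t^{\wt(w_1)+\wt(w_2)}\phi(w_1\otimes w_2\otimes w)
=\sum_{h,i}\lambda_{w,h,i}(w_1\otimes w_2)\,t^h(\log t)^i.$$
Since $\Lambda$ is finitely generated, $i$ is bounded and there is a constant $C$ such
that
$$\lambda_{w,h,i}=0\quad\mbox{ if $w$ has level at most $l$ and }{\rm Re}\,h<-C-l.
\eqno{(3.2)}$$
We regard $\lambda_{w,h,i}$ as an $F$-valued functional on $M_1\otimes M_2$ with the
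points $1$ and $0$. The equation $\phi\nabla_1=\partial_t\phi$ says that
$$\lambda_{w,h,i}\circ\omega(y)=h\lambda_{w,h,i}+(i+1)\lambda_{w,h,i+1}.\eqno{(3.3)}$$
Let $a\in V_+$ be homogeneous and let $f=O(y^{-j})$, $j\geq1$, have poles only at $0$
and $1$. We apply (3.1) to $t^{\wt(a)-1}f((y-z_2)/t)$. If $w$ has level at most $l$,
this expresses $\lambda_w\circ a(f)$ as a finite sum of terms $b(t)\lambda_{w'}$, where
$$b(t)\in t^{\wt(a)-1+j}F[[t]]\quad\mbox{ and $w'$ has level at most }l+\wt(a)-1.$$
By iteration and (3.2), all exponents of $t$ in
$\lambda_w\circ a^1(f_1)\cdots a^e(f_e)$ have real part at least $-C-l+\sum j_i$.
Therefore the composite of $\lambda_{w,h,i}$ with any $\C$-linear map $F\to\C$ lies in
some $\CD_K$, and it has generalized weight $h$ by (3.3). Since $\dim P_h<\infty$,
Lemma \ref{DK} identifies $\lambda_{w,h,i}$ with an element of $F\otimes P_h^*$. As
$L(0)$ is semisimple on $P$, (3.3) gives $\lambda_{w,h,i}=0$ for $i>0$.

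Define $\phi^\circ(v\otimes w)=\langle\lambda_{w,h,0},v\rangle$ for $v\in P_h$. Then
$\phi=\phi^\circ t^\epsilon\sigma$ on tensors. The functions $(y-z_i)^{-j}$ with
$i\geq2$ do not depend on $t$, and $\phi$ kills the corresponding relations. Since the
coefficients of $\CY$ span $P$, it follows that $\phi^\circ$ kills the relations of
$\CH^\circ$, as required.
\prend

\section{The coefficient functions}
Let $M,N\in\CS$ and let $\CY$ be an intertwining operator of type $\binom{V}{M\,N}$.
For $w\in M\otimes N$ we denote by $\CY_n(w)\in V_n$ the component of weight $n$ of the
image of $w$ under $w_1\otimes w_2\mapsto\CY(w_1,1)w_2$. For a linear functional $\eta$
on $R_V$, we consider the coefficient function
$$n\longmapsto\eta(\CY_n(w)).$$
If $M=N=V$, it vanishes as soon as $n$ exceeds the level of $w$, by the definition of
$C_2(V)$. We will extend this fact to all $M$ and $N$, for two kinds of $\eta$.
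Let $R_+$ be the image of $V_+$ in $R_V$.

\begin{lmm}\label{TG}
There is $n_0$ such that the image of $\CY_n(w)$ lies in $R_+^2$ whenever $n>n_0$ and
$w$ has level less than $n$.
\end{lmm}

\pr
Let $\eta\in V_n^*$ factor through $R_+/R_+^2$ and set $\lambda=\eta\circ\CY_n$. By
(2.2), we have $\lambda\circ\omega(y)=n\lambda$, and $\lambda\circ a(f)=0$ if
$0<\wt(a)<n$ and $f$ vanishes at $\infty$. So we may use Lemma \ref{RD} with
$(z_1,z_2,s)=(1,0,0)$ on levels less than $n$. If $n>\max l_\alpha+1$, we obtain
$n\lambda(e_\alpha)=\sum c_{\alpha\beta}\lambda(e_\beta)$ for a matrix
$(c_{\alpha\beta})$ independent of $n$ and $\eta$. If $n$ is not one of its
eigenvalues, then all $\lambda(e_\alpha)$ vanish, and so does $\lambda$ on all levels
less than $n$.
\prend

The case of a homomorphism $x$ lies deeper. For the Fock modules of a Heisenberg VOA,
which are $C_1$-cofinite, one finds coefficient functions $b^n/n!$ with $b\neq0$. Hence
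the finiteness of $\CS$ is essential in the next theorem.

\begin{thm}\label{TR}
For every algebra homomorphism $x:R_V\to\C$, there is $d\geq0$ such that
$x(\CY_n(w))=0$ whenever $w$ has level $l$ and $n>l+d$.
\end{thm}

We will prove it by showing that $s=\infty$ is a regular singular point of $\nabla$.
For this we reduce modulo a prime. Finitely many of the spaces $\CH(M_1,\dots,M_k)$,
finitely many bases of them and finitely many identities between their vectors involve
only finitely many rational functions. Let $B\subseteq\C$ be a finitely generated ring
containing their coefficients. ``For almost all $\fp$'' will mean for all maximal
ideals $\fp$ of $B[b^{-1}]$, for a suitable $0\neq b\in B$. Such ideals exist, and the
residue field $\kappa$ is finite, say of characteristic $p$. For almost all $\fp$ our
data can be reduced modulo $\fp$, bases remain bases, and identities persist. Since
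$(s\partial_s)^p=s\partial_s$ in characteristic $p$, the $p$-curvature
$\psi=\nabla^p-\nabla$ is a linear operator. For $m\geq1$ we set
$$\Psi_m(M_1,\dots,M_k;z_1,\dots,z_k)=\tr\,\psi^m\in\kappa(z_1,\dots,z_k,s)$$
and extend it additively to direct sums. It is symmetric in the pairs $(M_i,z_i)$.

\begin{lmm}\label{PL}
Fix a bound for $k$. For almost all $\fp$, every $\Psi_m(M_1,\dots,M_k)$ is a
polynomial of degree at most $m$ in $(sz_1)^p,\dots,(sz_k)^p$, and
$$\Psi_m(M_1,M_2,M_3,\dots;z_2,z_2,z_3,\dots)
=\Psi_m(M_1\boxtimes M_2,M_3,\dots;z_2,z_3,\dots).\eqno{(4.1)}$$
\end{lmm}

\pr
We use the following remark. If a linear operator preserves a finitely generated
module over an integrally closed domain, and this module spans the space over the
fraction field, then the traces of its powers lie in that domain.

By Lemma \ref{RD}, the span of the $e_\alpha$ over $\kappa[z_i,(z_i-z_j)^{-1},s]$ is
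stable under $\nabla$, and so $\Psi_m$ lies in this ring. By Proposition \ref{FA},
$\CH$ has a basis whose image under $\sigma$ is congruent modulo $t$ to a basis of
$\CH^\circ$. The matrix of $\nabla$ in this basis is regular at $t=0$, where it
becomes the matrix of $\nabla$ on $\CH^\circ$. The same is then true of $\psi$. Hence
$\Psi_m$ has no pole along $z_1=z_2$ and (4.1) holds. By symmetry, $\Psi_m$ is a
polynomial.

The relations (3.1) are homogeneous when the degree of a tensor is its level, and
$\nabla$ has degree zero. Computing in a basis chosen from the $e_\alpha$, we see that
$\Psi_m$ is homogeneous of degree zero, that is, a polynomial in the $sz_i$. Since
$\psi$ commutes with $\nabla_i$, we have $\partial_{z_i}\Psi_m=0$, and so only $p$-th
powers occur. Finally, let $\Lambda_\infty$ be the span of the $s^{-l_\alpha}e_\alpha$
over $\kappa(z_1,\dots,z_k)[s^{-1}]$. The operator $\omega(y)$ raises levels by at most
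one, so Lemma \ref{RD} gives $\nabla\Lambda_\infty\subseteq s\Lambda_\infty$. Therefore
$s^{-p}\psi$ preserves $\Lambda_\infty$ and $\deg_s\Psi_m\leq pm$.
\prend

The finiteness of $\CS$ enters in the next lemma.

\begin{lmm}\label{CO}
For almost all $\fp$, the characteristic polynomial of $\psi$ on $\CH(M,N)$ has its
coefficients in $\kappa$.
\end{lmm}

\pr
Set $\nu=\dim\CH(M,N)$. We may assume $p>\nu$, and so it suffices to show that
$\Psi_m(M,N)\in\kappa$ for $m\leq\nu$. We use Lemma \ref{PL} for $k\leq\nu+3$.

Let $K$ be the fusion algebra of $\CS$ over $\kappa$. The fusion algebra over $\C$ is
commutative and semisimple \cite[Proposition 3.1.8]{EGNO}, so its discriminant is a
nonzero integer. Hence $K$ is separable for almost all $\fp$. The kernel $J$ of the
multiplication $K\otimes K\to K$ then satisfies $J=J^2$, and it is generated by the
elements $Q\otimes1-1\otimes Q$ with $Q\in\CS$. Define a linear map
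$\Theta:K\otimes K\to\kappa[u,v,s]$ by
$\Theta(N_1\otimes N_2)=\Psi_m(N_1,N_2;u,v)$.

Take $N_1,N_2,Q_1,\dots,Q_{m+1}\in\CS$. By the degree bound, every monomial of
$$\Psi_m(N_1,N_2,Q_1,\dots,Q_{m+1};u,v,z_1,\dots,z_{m+1})$$
omits at least one $z_i$. Therefore the alternating sum of its values at the $2^{m+1}$
points with $z_i\in\{u,v\}$ is zero. By the symmetry and (4.1), this means that
$$\Theta\Big((N_1\otimes N_2)\prod_{i=1}^{m+1}(Q_i\otimes1-1\otimes Q_i)\Big)=0.$$
Thus $\Theta$ vanishes on $J^{m+1}=J$, and so
$$\Psi_m(M,N;u,v)=\Psi_m(V,M\boxtimes N;u,v)=\Psi_m(M\boxtimes N,V;u,v).$$
In Proposition \ref{FA} for the pair $(V,Q)$ we have $\sigma(\1\otimes w)=w$. Hence
$\nabla$ has the same matrix on $\CH(V,Q)$ as on $\CH(Q)$ in suitable bases, and the
middle term does not depend on $u$. Similarly the last term does not depend on $v$. A
polynomial in $su$ and $sv$ with these two properties is a constant.
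\prend

\noindent
{\bf Proof of Theorem \ref{TR}}\quad
For $w\in M\otimes N$ of level $l$, consider the generating series
$$G(w)=\sum_{n\geq0}x(\CY_n(w))(z_1-z_2)^{n-l}s^n.$$
By (2.2), and since $x$ is a homomorphism which kills $L(-1)V\subseteq C_2(V)$, this
defines a linear map $G:\CH(M,N)\to\C(z_1,z_2)((s))$ with $G\nabla=s\partial_sG$. We may
assume $\nu=\dim\CH(M,N)>0$. Choose a cyclic vector $e$ for $\nabla$, with
$$\nabla^\nu e+b_1\nabla^{\nu-1}e+\cdots+b_\nu e=0,\qquad b_i\in\C(z_1,z_2,s).
\eqno{(4.2)}$$

We show that the $b_i$ are bounded at $s=\infty$, by the argument of \cite{K}.
Suppose that $\mu=\max_i(\deg_sb_i)/i$ is positive, and adjoin $s^\mu$. In the basis
$s^{-i\mu}\nabla^ie$ $(0\leq i<\nu)$ we have $\nabla=s\partial_s+s^\mu(A_0+A_1)$, where
$A_0$ is a non-nilpotent companion matrix over $\C(z_1,z_2)$ and $A_1$ vanishes at
$s=\infty$. For almost all $\fp$, the matrix $A_0$ remains non-nilpotent, and
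$s^{-p\mu}\psi$ takes the value $A_0^p$ at $s=\infty$. Then some eigenvalue of $\psi$ has
a pole, which contradicts Lemma \ref{CO}.

Now specialize $z_1,z_2$ to general complex numbers. By Lemma \ref{RD}, the power
series $G(e_\alpha)$ satisfy a system
$s\partial_sG(e_\alpha)=\sum c_{\alpha\beta}(s)G(e_\beta)$ with polynomial
coefficients. A formal power series solution of such a system converges, and it is
entire because there is no other finite singularity. On the other hand, the
$G(e_\alpha)$ are combinations of $G(e)$ and its derivatives with rational
coefficients, and (4.2) gives an equation for $G(e)$ which satisfies Fuchs' condition
at $\infty$. So the $G(e_\alpha)$ have polynomial growth, and hence they are
polynomials. Let $d\geq0$ bound their degrees. Then Lemma \ref{RD} gives
$\deg_sG(w)\leq l+d$ for every $w$ of level $l$.
\prend

\section{The trace functions}
We now let $V$ and $\CS$ be as in Main Theorem. Let $(\cdot,\cdot)$ be the invariant
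bilinear form on $V$ with $(\1,\1)=1$. We say that $u\in V$ has {\it depth at least $L$}
if
$$\langle w',Y(u,z)w\rangle=0\quad\mbox{ for all }M\in\CS,\ w\in M_{(l)},\
w'\in M'_{(l')}\mbox{ with }l+l'<L.$$
For $M\in\CS$ we have $M'\in\CS$. The skew-symmetry and the adjoint \cite{FHL} give an
intertwining operator $\CY^M$ of type $\binom{V}{M\,M'}$ with
$$(u,\CY^M(w,1)w')=\langle e^{L(1)}w',Y(u,-1)e^{L(1)}e^{\pi iL(0)}w\rangle.$$
Since $e^{\pm L(1)}$ do not raise levels, an element $u\in V_n$ has depth at least $L$
provided that
$$(u,\CY^M_n(w))=0\quad\mbox{ for all $M\in\CS$ and all $w\in M\otimes M'$ of level less
than }L.\eqno{(5.1)}$$

We recall Zhu's formula for two-point functions. Set
$Y(e^{zL(0)}u,e^z-1)=\sum u[m]z^{-m-1}$. For $m\geq2$, let $\wp_m(z,\tau)$ be the
elliptic function for the lattice $2\pi i(\Z\tau+\Z)$ which is holomorphic off the
lattice and equals $z^{-m}+O(z)$ at $0$. Define
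$$F_M(u,v;z,\tau)=Z_M(u[-1]v,\tau)+\sum_{m\geq1}\wp_{m+1}(z,\tau)Z_M(u[m]v,\tau).
\eqno{(5.2)}$$
By \cite[Section 4.3]{Z}, its expansion in $1<|e^z|<|q|^{-1}$ is
$$F_M(u,v;z,\tau)=\tr_M\,Y(e^{zL(0)}u,e^z)Y(v,1)q^{L(0)-c/24}.\eqno{(5.3)}$$
This is an identity of formal series and needs no finiteness condition on $V$.

\begin{prn}\label{WR}
Let $n\geq2$ and let $0\neq u\in V_n$ be orthogonal to $C_2(V)$. Assume that $L(2)^ju$
has depth at least $n-2j-d$ for every $j\geq0$. Then
$$n\leq4d-12\mu+|\CS|-1,\qquad\mbox{where }\mu=\min_{M\in\CS}{\rm Re}(h_M-c/24).$$
\end{prn}

\pr
Since $L(-2)C_2(V)\subseteq C_2(V)$, all $L(2)^ju$ are orthogonal to $C_2(V)$. So they
are killed by $L(1)$ and by $L(m)$ for $m\geq3$, and
$L[0]=L(0)+\frac12L(1)-\frac16L(2)+\cdots$ acts on their span as $L(0)-\frac16L(2)$.
Therefore
$$u^j=e^{-L(2)/12}L(2)^ju\in V_{[n-2j]}.$$
Let $\Gamma=\Gamma^0(2)$ be the group of matrices in $SL_2(\Z)$ with even upper right
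entry. It has the coset representatives $1$, $T:\tau\mapsto\tau+1$ and
$S:\tau\mapsto-1/\tau$. In terms of the Eisenstein series with constant term $1$,
$$A=2E_2(\tau)-E_2(\tau/2)\quad\mbox{ and }\quad
B=\frac1{10}\big(9E_4(\tau)+E_4(\tau/2)\big)$$
are modular forms for $\Gamma$ of weights $2$ and $4$. Both equal $1+24q^{1/2}+O(q)$, so
that $X=B/A=1+O(q)$. Moreover $A|_2S=-2+O(q)$. Set $m=\lfloor n/2\rfloor$. For
$v\in V_{[k]}$ with $k\leq n$, we define
$$f_M=\sum_{j=0}^m\frac{A^{m-j}B^j}{12^jj!}F_M(u^j,v;-\pi i\tau,\tau)
=A^mF_M\big(e^{(X-1)L(2)/12}u,v;-\pi i\tau,\tau\big).$$
The group $\Gamma$ fixes the half period $-\pi i\tau$. By (5.2) and the modular
invariance, the $f_M$ are holomorphic and span a $\Gamma$-stable space of weight
$w=2m+n+k\leq3n$.

We first look at the cusp $\infty$. At $e^z=q^{-1/2}$, the part of (5.3) which goes from
level $l$ to level $l'$ and back carries the power $q^{h_M-c/24+(l+l')/2}$. Using the
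assumption on depths and $(X-1)^j=O(q^j)$, we obtain
$$f_M\in q^{h_M-c/24+(n-d)/2}\C[[q^{1/2}]].\eqno{(5.4)}$$
At the other cusp, the $f_M|_wS$ span the same space as the functions
$$g_M=(A|_2S)^mF_M\big(e^{(X|_2S-1)L(2)/12}u,v;\pi i,\tau\big)
\in q^{h_M-c/24}\C[[q]].\eqno{(5.5)}$$

We next choose $v$ so that $g_V\neq0$. By (5.3), the coefficient of $q^{-c/24}$ in $g_V$
is $(-2)^m$ times the value at $y=-1$ of the rational function
$$(\1,Y(y^{L(0)}u',y)Y(v,1)\1),\eqno{(5.6)}$$
where $u'$ does not depend on $v$ and $u'-u$ is a sum of quasi-primary vectors of weight
less than $n$. Since $V_n=(V_n\cap\ker L(1))+L(-1)V_{n-1}$, there is a quasi-primary
$v'\in V_n$ with $(u,v')\neq0$. For $v'$ in place of $v$, the function (5.6) equals
$(-y)^n(y-1)^{-2n}(u,v')$. Hence some $L[0]$-homogeneous component $v$ of $v'$ gives
$g_V\neq0$, and its $L[0]$-weight is at most $n$.

For this $v$, choose a basis $f_1,\dots,f_e$ of the span of the $f_M$, where
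$1\leq e\leq|\CS|$. The Wronskian $\Omega=\det\big((q\frac{d}{dq})^{i-1}f_j\big)$ is
nonzero and holomorphic, and it has weight $e(w+e-1)$ for $\Gamma$ with a character. By
(5.4) and (5.5), the leading exponents $\alpha$ of $\Omega$ and $\beta$ of $\Omega|S$
satisfy
$${\rm Re}\,\alpha\geq e\Big(\mu+\frac{n-d}2\Big),\qquad{\rm Re}\,\beta\geq e\mu.$$
The product $\Omega\cdot(\Omega|T)\cdot(\Omega|S)$ has weight $3e(w+e-1)$ for
$SL_2(\Z)$ with a character, and its leading exponent is $2\alpha+\beta$. Applying the
valence formula to its twelfth power, we get $2\alpha+\beta\leq e(w+e-1)/4$. Hence
$n-d+3\mu\leq(3n+e-1)/4$, which is the desired inequality.
\prend

We can now prove Main Theorem. First let $0\neq u\in V_n$ be orthogonal to the inverse
image of $R_+^2$, where $n>2$ exceeds the numbers $n_0$ of Lemma \ref{TG} for all
$\CY^M$. Then $L(2)u=0$, and $u$ has depth at least $n$ by (5.1). So Proposition
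\ref{WR} with $d=0$ bounds $n$. Therefore $R_+/R_+^2$ is finite dimensional and $R_V$ is
finitely generated.

Suppose that $\dim R_V=\infty$. By the Nullstellensatz, there is a homomorphism
$x:R_V\to\C$ with $x(R_+)\neq0$. Define $u_{(n)}\in V_n$ by $(u_{(n)},v)=x(v)$ for
$v\in V_n$. Taking powers of a homogeneous element on which $x$ does not vanish, we see
that $u_{(n)}\neq0$ for infinitely many $n$. These vectors are orthogonal to $C_2(V)$
and satisfy $L(2)u_{(n)}=x(\omega)u_{(n-2)}$. By Theorem \ref{TR} and (5.1), there is
$d$ such that $u_{(n)}$ has depth at least $n-d$ for all $n$. This contradicts
Proposition \ref{WR}, and Main Theorem is proved.
\prend

It remains to prove the other two statements of the introduction. \\

\noindent
{\bf Proof of Corollary \ref{CH}}\quad
If $V$ is rational and $C_2$-cofinite, then its simple modules are $C_2$-cofinite
\cite{ABD}, hence $C_1$-cofinite. They form a fusion family by \cite{H2}, and it is
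modular invariant by \cite{Z}, \cite{DLM}. Conversely, a modular invariant fusion
family makes $V$ $C_2$-cofinite by Main Theorem. By \cite[Main Theorem 1.2]{WY}, a
simple $C_2$-cofinite VOA is rational if the $S$-transform of $Z_V(v,\tau)$ is a linear
combination of the trace functions of simple modules, with coefficients independent of
$v$ and $\tau$. This holds in our case. \\

\noindent
{\bf Proof of Theorem \ref{EX}}\quad
Let $I$ be the ideal of $R_W$ generated by the image of $V_+$. Since $W$ is a
$C_1$-cofinite $V$-module, $R_W/I$ is finite dimensional, and so $R_W$ is a finite
$R_V$-module. In particular, $R_W$ is finitely generated if $R_V$ is. Let $\pi:W\to V$
be a $V$-module projection. On each pair of simple summands of $W$, the map
$\pi\circ Y$ is an intertwining operator to which Section 4 applies. We note that levels
do not exceed weights in $W$.

Assume that $R_W$ is finitely generated, and let $\eta\in V_n^*$ factor through
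$R_+/R_+^2$. If $n$ is large, then $\eta\circ\pi$ kills $C_2(W)$ by Lemma \ref{TG}. It
also kills $a_{-1}w$ for $a\in V_+$ and $w\in W_+$, and so it factors through
$R_W/I(R_W)_+$. This space is finite dimensional because $I$ is finitely generated.
Hence $\eta=0$ for large $n$, and $R_V$ is finitely generated.

We next show that every homomorphism $x:R_V\to\C$ extends to $R_W$. Since $R_W$ is
finite over $R_V$, it suffices to prove $x(a)=0$ for $a\in V\cap C_2(W)$. By Theorem
\ref{TR}, there is $d$ such that $x\circ\pi$ kills the graded subspace
$$U=\Span\{v_{-1-i}w,\ b_{-1-j}w\mid v\in V,\ b,w\in W,\ i\geq1,\ j>d\}.$$
Let $W^N$ be the span of the vectors $b^1_{-1-j_1}\cdots b^e_{-1-j_e}\1$ with
$j_i\geq0$ and $\sum j_i\geq N$. By \cite{L}, we have $W^1=C_2(W)$, and
${\rm gr}\,W=\oplus_NW^N/W^{N+1}$ is a commutative algebra with a derivation $\partial$
induced by $L(-1)$. It is generated by $R_W$ as a differential algebra. Let
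$b_1,\dots,b_e$ generate $R_W$ over $R_V$, and let $D$ be the quotient of ${\rm gr}\,W$
by the ideal generated by all $\partial^iv$, where $i\geq1$ and $v$ lies in the image of
$R_V$. The minimal primes of $D$ are $\partial$-stable. In a differential domain of
characteristic zero, an element which is integral over the constants is a constant.
Hence $\partial^jb_i$ is nilpotent in $D$ for $j\geq1$. The quotient of $D$ by all
$\partial^jb_i$ with $j>d$ is thus generated over $R_W$ by finitely many homogeneous
nilpotent elements, and so it vanishes in large degrees. This gives
$W^N\subseteq U+W^{N+1}$ for large $N$. Since the filtration is finite on each weight
space, $W^N\subseteq U$ for large $N$. Now $a\in V\cap C_2(W)$ satisfies
$(a_{-1})^N\1\in W^N$, and therefore $x(a)^N=0$.

So $X_W\to X_V$ is finite and surjective, and one of them is a point exactly when the
other is. This proves the assertion on $C_2$-cofiniteness. Finally, an affine Poisson
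variety has finitely many symplectic leaves if and only if all its irreducible closed
Poisson subvarieties are generically symplectic. These subvarieties of $X_V$ are exactly
the images of those of $X_W$, since the minimal primes over a Poisson ideal are Poisson.
The maps between them are generically \'etale, and the assertion on the quasi-lisse
property follows.
\prend

\end{document}
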